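\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Non-orientable Tilings and Constant Terms]
{Non-orientable Tilings, Free Fermions and Macdonald's Constant Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading constant in the number of triangulations of a closed non-orientable surface with prescribed vertex degrees, all divisible by six, and likewise for quadrangulations with degrees divisible by four. It is given by the Eskin--Okounkov formula for the volumes of strata of abelian differentials, with $\pi s/\sin \pi s$ replaced by a quotient of Gamma functions. The proof cuts off long M\"obius bands, counts the remaining translation surfaces by free fermions, and sums over the bands by Macdonald's constant term identity.
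\end{abstract}
\maketitle

\section{Introduction}

This paper is about counting surfaces that are flat away from a few points. Glue equilateral triangles into a closed surface so that $n$ vertices have prescribed degrees and all the others have degree six. How many such surfaces are there with at most $2N$ triangles, when $N$ is large? The same question can be asked for squares.

For oriented surfaces the tilings are lattice points in a moduli space of flat metrics, and the leading constant of the count is a Masur--Veech volume. Thurston \cite{Th} took this point of view for the sphere. Eskin and Okounkov \cite{EO1} computed the volumes of all strata of abelian differentials by counting covers of a torus, building on \cite{BO}. Their answer is a polynomial in the Taylor coefficients of
\[
\Phi_0(s)=\frac{\pi s}{\sin \pi s},
\]
whose structure was studied further in \cite{CMZ, CMSZ}. The method was extended to the pillowcase in \cite{EO2}, and by Engel \cite{En} to oriented triangulations and quadrangulations with any prescribed degrees.

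For non-orientable surfaces the characters of the symmetric groups must be replaced by zonal spherical functions \cite{GJ}. We know of no counterpart for these of the hook formulas on which \cite{EO2, En} rely. One should also expect the count to be concentrated on degenerate surfaces, since in the hyperbolic setting short one-sided geodesics make the natural volume infinite \cite{No, Ge}. The closest earlier results concern the quotient of a torus by a single reflection. Hahn and Markwig \cite{HM} and Lemoine \cite{Le} expressed its simple Hurwitz numbers in the bosonic Fock space. Squares and triangles have mirrors in four and six directions, and to our knowledge no formula for the leading constant has been published in these cases.

We give such a formula whenever the cone angles are multiples of $2\pi$, which is the analogue of the setting of \cite{EO1}. It holds for every Euler characteristic and every number of cone points (Theorem \ref{thm:Main}). If the tiling of the plane has mirrors in $r$ directions, one replaces $\Phi_0$ in the Eskin--Okounkov polynomial by
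\begin{equation}\label{eqn:Phi}
\Phi_r(s)=\frac{\Gamma(1+s)\,\Gamma(1-2s)\,\Gamma(1-rs)}{\Gamma(1-s)^2\,\Gamma(1-(r-1)s)}.
\end{equation}
Odd zeta values appear as a result. For instance, there are asymptotically $\frac49\zeta(3)N^3$ triangulations with at most $2N$ triangles whose only irregular vertex has degree $12$. When that vertex has degree $18$, the proportion of orientable triangulations tends to $3/539$. Here and below, surfaces are weighted by the inverse of their number of automorphisms. We do not treat other cone angles, nor the count at one exact value of the area.

The proof has three steps. The first shows that almost every tiled surface is a translation surface whose ends are closed up by long thin M\"obius bands. It uses Delaunay decompositions in the manner of Masur and Smillie \cite{MS}. The second counts translation surfaces with cylindrical ends in prescribed directions. A shearing bijection makes the ends parallel, and the count then becomes a trace on the Fock space. The result depends only on which partial sums of the periods of the ends vanish. For one zero in genus zero this dependence is known from \cite{GT, CP}, and Sauvaget \cite{Sa} has studied related intersection numbers in higher genus. The third step is the sum over the periods of the M\"obius bands. They are the multiples of the vectors of a root system, of type $G_2$ for triangles and $B_2$ for squares, and the sum is evaluated by Macdonald's constant term identity \cite{Ma, Op}.

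Section \ref{sec:Fermion} collects what we need about free fermions. Section \ref{sec:Feynman} writes the Eskin--Okounkov polynomial as a Feynman rule and obtains it from a trace. Section \ref{sec:Ends} counts translation surfaces with ends, and Section \ref{sec:Bands} deals with the M\"obius bands. The asymptotic formula is stated and proved in Section \ref{sec:Main}, and Section \ref{sec:Examples} works out special cases.

\section{Free Fermion System}\label{sec:Fermion}

Throughout, $\bk=(k_1,\dots,k_n)$ is a sequence of $n\ge1$ positive integers with sum $|\bk|$, and
\[
d=|\bk|+1 .
\]
For $I\subset\{1,\dots,n\}$ we write $\bk_I$ for the corresponding subsequence.

\subsection{The Fock space}
The fermionic Fock space (see \cite{BO}) has a basis $|\lambda,c\rangle$ indexed by a partition $\lambda$ and a charge $c\in\bZ$. The occupied sites of $|\lambda,c\rangle$ are $\lambda_i-i+\frac12+c$. Let $\psi_x,\psi_x^*$ be the creation and annihilation operators, $x\in\bZ+\frac12$, and put
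\[
\beta_a=\sum_x\psi_{x-a}\psi_x^*\quad(a\ne0),\qquad
P_j=\sum_x x^j:\!\psi_x\psi_x^*\!:\quad(j\ge0).
\]
Identify each charge sector with the ring of symmetric functions by $|\lambda,c\rangle=s_\lambda$. For $a>0$, the operator $\beta_{-a}$ is then multiplication by the power sum $p_a$, and $\beta_a=a\,\partial/\partial p_a$.

The $P_j$ are diagonal, and we view them as functions of $(\lambda,c)$. Thus $P_0=c$, and the energy is $H=P_1=|\lambda|+c^2/2$. With $Q_j(\lambda)=P_j(\lambda,0)$ we have
\begin{equation}\label{eqn:Shift}
P_j=\sum_{i=1}^j\binom ji c^{j-i}Q_i+\frac{c^{j+1}}{j+1}+(\text{lower powers of }c).
\end{equation}
Filter the polynomial ring $\cA=\bQ[P_0,P_1,\dots]=\bQ[c,Q_1,Q_2,\dots]$ by giving $P_j$ and $Q_j$ the \emph{weight} $j+1$.

\subsection{Central characters}
In the group algebra of $S_{|\lambda|}$, add up the products $\gamma_1\cdots\gamma_n$ over all $n$-tuples of disjoint cycles of lengths $k_1,\dots,k_n$. A cycle of length one is a chosen point. This central element acts on the representation $\lambda$ by a scalar $f_\bk(\lambda)$.

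By \cite{IO}, $f_\bk$ is a polynomial in the $Q_j$. For a single cycle, $f_k$ has weight $k+1$ and its top part is
\begin{equation}\label{eqn:Top}
-\frac1{k^2}\,[z^{-1}]\;z^k\exp\Big(-k\sum_{j\ge1}Q_jz^{-j-1}\Big).
\end{equation}
Define $g_I\in\cA$ by
\begin{equation}\label{eqn:g}
f_{\bk_J}=\sum_{\cP}\prod_{I\in\cP}g_I ,
\end{equation}
where $\cP$ runs over the set partitions of $J$. The second part of the next lemma is a known factorization property of characters; compare \cite{Sn}.

\begin{lemma}\label{lm:Weight}
In the variables $P_j$, the top part of $f_k$ is
\[
F_k=-\frac1{k^2}\,[t^{k+1}]\exp\Big(-k\sum_{j\ge0}P_jt^{j+1}\Big).
\]
The weight of $g_I$ is at most $|\bk_I|-|I|+2$.
\end{lemma}

\begin{proof}
In top weight, (\ref{eqn:Shift}) says that
\[
\sum_{j\ge0}P_jz^{-j-1}=-\log(1-c/z)+\sum_{j\ge1}Q_j(z-c)^{-j-1}.
\]
The residue (\ref{eqn:Top}) is unchanged by $z\mapsto z-c$, which gives the first claim.

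Let $\gamma\in S_{|\bk|}$ have cycle type $\bk$. The formula of \cite{FS} reads
\[
k_1\cdots k_n\,f_\bk(\lambda)=\sum_{\sigma\sigma'=\gamma}\operatorname{sgn}(\sigma)\,N^\lambda(\sigma,\sigma').
\]
Here $N^\lambda$ counts the ways to assign a column to each cycle of $\sigma$ and a row to each cycle of $\sigma'$, so that any two intersecting cycles determine a box of $\lambda$. The summand is multiplicative over the orbits of $\langle\sigma,\sigma'\rangle$. Hence $g_I$ is given by the same formula for $\bk_I$, restricted to transitive pairs. By Euler's formula a transitive pair has at most $|\bk_I|-|I|+2$ cycles in all. So $g_I(t\lambda)=O(t^{|\bk_I|-|I|+2})$, where $t\lambda$ is the diagram dilated by $t$ in both directions.

On the other hand, $t^{-j-1}Q_j(t\lambda)$ tends to $j\iint_\lambda(x-y)^{j-1}dx\,dy$. This is $Q_j(\lambda)$ plus a linear combination of lower $Q_i(\lambda)$, so the limits are algebraically independent. Therefore the weight of a polynomial in the $Q_j$ is its largest order of growth under dilation.
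\end{proof}

\subsection{Thermal expectation values and Wick theorem}
Let $\epsilon_1,\dots,\epsilon_\ell$ be commuting variables of square zero, and let $\epsilon_I=\prod_{i\in I}\epsilon_i$. For a sequence $w=(w_1,\dots,w_\ell)$ of nonzero integers or vectors, put $w_I=\sum_{i\in I}w_i$ and
\begin{equation}\label{eqn:Bw}
B_w(s)=\Phi_0(s)\sum_{I:\,w_I=0}\epsilon_I\,s^{|I|}.
\end{equation}
The sum includes $I=\emptyset$.

Fix nonzero integers $a_1\le\dots\le a_\ell$, and let $\Psi=(1+\epsilon_1\beta_{a_1})\cdots(1+\epsilon_\ell\beta_{a_\ell})$. For $h>0$ and $f\in\cA$ define
\[
\bE(f)=\frac{\Tr(e^{-hH}f\,\Psi)}{\Tr(e^{-hH}\Psi)} .
\]
If $f$ depends only on $\lambda$, the sum over $c$ cancels, and the traces may be taken in charge zero. Including all charges makes the Wick theorem available, a device also used in \cite{Bo}. We write $\kappa$ for the joint cumulants with respect to $\bE$.

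\begin{lemma}\label{lm:Wick}
For $m\ge1$ and $J=j_1+\dots+j_m$,
\[
\lim_{h\to0}h^{J+1}\kappa(P_{j_1},\dots,P_{j_m})=J!\,[s^{J+2-m}]B_a(s).
\]
\end{lemma}

\begin{proof}
The coefficient of $\epsilon_I$ in the cumulant is the connected correlator, in the state given by $e^{-hH}$, of the $M=m+|I|$ bilinears $P_{j_1},\dots,P_{j_m}$ and $\beta_{a_i}$, $i\in I$. By the Wick theorem it is the sum of the contractions that join them in a single loop. The propagators are
\[
\langle\psi_x\psi^*_x\rangle=\rho(hx),\qquad\langle\psi^*_x\psi_x\rangle=1-\rho(hx),\qquad\rho(y)=\frac1{1+e^y}.
\]

Suppose $M\ge2$. A loop vanishes unless $a_I=0$. If $a_I=0$, then up to a sign fixed by the pattern of contractions, it is the sum over $x$ of $\prod_i(x+O(1))^{j_i}$ times $M$ propagators at points $h(x+O(1))$. The shifts $O(1)$ depend only on the loop. A loop moves at least once to the right and once to the left in the operator product. So both kinds of propagator occur, and the summand decays exponentially in $h|x|$. After multiplication by $h^{J+1}$ we have a Riemann sum, whose limit does not see the shifts.

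Without shifts, the signed sum of the products of propagators is the connected correlator of $M$ copies of $\psi_x\psi_x^*$. This is the $M$-th cumulant of a Bernoulli variable of mean $\rho(y)$, where $y=hx$, and it equals $(-\partial_y)^{M-1}\rho(y)$. Since $-\int e^{sy}\rho'(y)\,dy=\Phi_0(s)$, the limit is
\[
\int_\bR y^J(-\partial_y)^{M-1}\rho(y)\,dy=J!\,[s^J]\,s^{M-2}\Phi_0(s).
\]
For $M=1$ the limit is $\int y^J(\rho(y)-1_{y<0})\,dy$, and integration by parts gives the same right side. Now sum over $I$.
\end{proof}

\section{Labelled Trees and Feynman Rule}\label{sec:Feynman}

\subsection{The Feynman rule}
Consider trees with $n$ white vertices, numbered $1,\dots,n$, and any number of unnumbered black vertices of valence at least two. Every edge joins a white vertex to a black one and is labelled by a nonnegative integer. For $n=1$ the only tree is a single white vertex. Let $J(v)$ be the sum of the labels at a vertex $v$.

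Given a series $B(s)=\sum_{j\ge0}b_js^j$, set $b_j=0$ for $j<0$ and
\[
E(t)=\exp\Big(\sum_{j\ge0}j!\,b_{j+1}t^{j+1}\Big).
\]
The factor at a vertex $v$ is
\[
\omega_v=\begin{cases}
(-1)^{\val(v)-1}k_i^{\val(v)-2}\,[t^{k_i+1-\val(v)-J(v)}]\,E(t)^{-k_i},&v\text{ white with number }i,\\[2pt]
J(v)!\;b_{J(v)+2-\val(v)},&v\text{ black}.
\end{cases}
\]
Define
\begin{equation}\label{eqn:C}
C(\bk;B)=\sum_{\text{labelled trees}}\ \prod_v\omega_v .
\end{equation}
This is a finite sum. If $b_j$ is given degree $j$, it is a homogeneous polynomial of degree $|\bk|-n+2$.

\subsection{Free field realization}
Define the connected expectation values $\bE^\circ$ by
\[
\bE(f_{\bk_J})=\sum_\cP\prod_{I\in\cP}\bE^\circ(\bk_I).
\]
For $\ell=0$ the next statement is a form of the formula of \cite{EO1}. The power counting in its proof follows \cite{EO1, CMZ}.

\begin{theorem}\label{thm:Feynman}
We have $\lim_{h\to0}h^{d}\,\bE^\circ(\bk)=C(\bk;B_a)$.
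\end{theorem}

\begin{proof}
Take $q$ monomials in the $P_j$, with $M$ factors and total weight $e$. By the Leonov--Shiryaev formula \cite{LS}, their joint cumulant is a sum over those set partitions of the $M$ factors that connect all the monomials. Each term is the product of the cumulants of the blocks. By Lemma \ref{lm:Wick}, a term with $\nu$ blocks is $O(h^{-(e-M+\nu)})$.

The monomials and the blocks are the vertices of a connected bipartite graph with $M$ edges. So $M\ge q+\nu-1$, with equality only for trees. Thus the cumulant is $O(h^{-(e-q+1)})$, and only trees contribute to this order.

In a tree, a block with one element replaces $P_j$ by $j!\,b_{j+1}$. A larger block gives the factor of a black vertex, and each of its edges acts on the adjacent monomial as $\partial/\partial P_j$, where $j$ is the label. The derivatives of $F_{k_i}$ at $P_j=j!\,b_{j+1}$ are the factors of the white vertices. By multilinearity and Lemma \ref{lm:Weight},
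\[
h^d\kappa(f_{k_1},\dots,f_{k_n})\longrightarrow C(\bk;B_a).
\]

Expanding the expectation of (\ref{eqn:g}) in cumulants gives $\bE^\circ(\bk)=\sum_\cP\kappa(g_I:I\in\cP)$. By Lemma \ref{lm:Weight} and the bound above, the term of $\cP$ is $O(h^{-(d-n+|\cP|)})$. Only the partition into singletons survives in the limit.
\end{proof}

\section{Translation Surfaces with Cylindrical Ends}\label{sec:Ends}

\subsection{Definitions}
Let $\Lambda\subset\bR^2$ be a lattice of covolume one, and let $T=\bR^2/\Lambda$. Let $w=(w_1,\dots,w_\ell)$ be a sequence of nonzero vectors of $\Lambda$.

A \emph{surface with ends $w$} is a connected surface $X$ with distinct marked points $x_1,\dots,x_n$ and a map to $T$, subject to two conditions.
\begin{itemize}
\item The map sends $x_i$ to $0$ with local degree $k_i$, and is a local homeomorphism elsewhere.
\item In the induced flat metric, $X$ is the union of a compact part and $\ell$ numbered half-infinite cylinders. The closed geodesics of the $i$-th cylinder, oriented as the boundary of the compact part, have period $w_i$.
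\end{itemize}
Such surfaces exist only if $\sum w_i=0$. Enlarge each cylinder until its boundary meets a marked point, and let $A(X)$ be the area that remains. Put
\[
Z_w(h)=\sum_X\frac{e^{-hA(X)}}{|\Aut X|}.
\]
Linear maps of determinant one preserve $Z_w$, so in this section we take $\Lambda=\bZ^2$.

\subsection{Horizontal ends}

\begin{lemma}\label{lm:Horizontal}
If $w_i=(-a_i,0)$ for all $i$, then
\[
[\epsilon_1\cdots\epsilon_\ell]\,\bE^\circ(\bk)=Z_w(h)\prod_{i=1}^\ell\frac{|a_i|}{2\sinh(h|a_i|/2)} .
\]
\end{lemma}

\begin{proof}
Consider compact, possibly disconnected surfaces over $T$, with marked points as above. We require the boundary to lie over the circle $y=\frac12$ and to consist of numbered circles of periods $w_i$. Each boundary circle carries a chosen point over $(\frac12,\frac12)$.

Cut such a surface along the preimage of $y=\frac12$. The result is a branched cover of a cylinder, whose degree is the area. Its monodromies along the bottom and the top are $\sigma$ and $\gamma_1\cdots\gamma_n\sigma$. For $\sigma$ of cycle type $\mu$, these covers are listed by the terms of $f_\bk\,p_\mu$, each with weight $1/z_\mu$, where $z_\mu$ is the order of the centralizer of $\sigma$.

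For $a>0$, the operator $\beta_a$ selects a top circle of length $a$ with a point on it and sets it aside as boundary. The operator $\beta_{-a}$ adds a pointed circle of length $a$. To recover the surface, we identify the resulting collection of circles with the bottom of the cover. There are $z_\mu$ ways to do so if the collection has type $\mu$, and none otherwise. Hence these surfaces are enumerated by the coefficient of $\epsilon_1\cdots\epsilon_\ell$ in the charge zero trace of $e^{-hH}f_\bk\Psi$.

Division by the trace of $e^{-hH}\Psi$ removes the components without marked points. So $\bE^\circ(\bk)$ enumerates the connected surfaces. Each of these comes from a surface with ends by cutting the $i$-th maximal cylinder at a height in $\frac12+\bZ_{\ge0}$ and choosing one of $|a_i|$ points. These choices give the product on the right.
\end{proof}

\subsection{Shearing}

\begin{lemma}\label{lm:Shear}
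Write $w_i=(u_i,v_i)$, and suppose that $v_I=0$ implies $u_I=0$ for every $I$. Let $w_i'=(0,v_i)$. Then there is a constant $K$ with
\[
e^{-Kh}Z_{w'}(h)\le Z_w(h)\le e^{Kh}Z_{w'}(h).
\]
\end{lemma}

\begin{proof}
All $v_i$ are nonzero. Let $X$ have ends $w$ or $w'$. The preimage of the circle $y=\frac12$ is a closed one-dimensional submanifold of $X$ that avoids the marked points. It meets the $i$-th end in $|v_i|$ horizontal rays, which run to the right if $v_i>0$ and to the left if $v_i<0$. Its noncompact components are lines, and they match the left rays with the right rays.

Choose one ray in each end, and number the others cyclically from it. There are $\prod|v_i|$ choices, both for $w$ and for $w'$. The matching of the numbered rays now belongs to a fixed finite set.

Regard the lines as the edges of a bipartite graph on $\{1,\dots,\ell\}$. A connected component $I$ has as many left rays as right rays. So $v_I=0$, and therefore $u_I=0$. Using a spanning forest, we can thus fix for each matching integers $t_e$ such that
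\[
u_i+\operatorname{sgn}(v_i)\sum_{e\ni i}t_e=0\qquad(1\le i\le\ell).
\]

Given $X$ with ends $w$, cut it along each line $e$. Reglue with a horizontal shift, so that $(t_e,0)$ is added to the period of a path that crosses $e$ upwards. The shifts are integers, so the new surface $X'$ again maps to $T$. Its $i$-th end is a cyclic union of $|v_i|$ horizontal half-strips, which is eventually a cylinder of period $(0,v_i)$. The lines, the chosen rays and the matching are unchanged. Hence the opposite shifts invert the construction, and we have a bijection that preserves automorphisms.

It remains to compare areas. The boundary of the $i$-th maximal cylinder of $X$ is cut into pieces. In $X'$ they are joined by horizontal segments into a closed curve of length at most $|w_i|+\sum_e|t_e|$. The region beyond this curve has no marked points, and all of it but a bounded area is a straight half-infinite cylinder. So $A(X')\le A(X)+K$. The same argument applies to the inverse construction.
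\end{proof}

\begin{theorem}\label{thm:Ends}
For every $w$, the limit $V(w)=\lim_{h\to0}h^{d-\ell}Z_w(h)$ exists, and
\[
V(w)=[\epsilon_1\cdots\epsilon_\ell]\,C(\bk;B_w).
\]
\end{theorem}

\begin{proof}
Choose a positive basis of $\Lambda$ whose first vector is parallel to none of the nonzero $w_I$. Then Lemma \ref{lm:Shear} applies, and $B_{w'}=B_w$. Rotate $w'$ by a right angle, and use Lemma \ref{lm:Horizontal} and Theorem \ref{thm:Feynman}.
\end{proof}

\section{Tiled Surfaces and Long M\"obius Bands}\label{sec:Bands}

\subsection{Reflection groups and root systems}
Let $W\subset O(2)$ be a finite group that preserves $\Lambda$ and contains $r\ge1$ reflections. Then $|W|=2r$ and $r\in\{1,2,3,4,6\}$. Put $G=\Lambda\rtimes W$.

A \emph{$G$-surface of type $\bk$} is a closed connected surface $S$ with distinct marked points $\Sigma=\{x_1,\dots,x_n\}$ and a maximal atlas on $S\setminus\Sigma$ whose transition maps lie in $G$. Near $x_i$ it is modelled on the $k_i$-fold cover of the plane branched at a point of $\Lambda$. By the Gauss--Bonnet formula, $\chi(S)=n-|\bk|$.

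For $r=6$, $G$ is the symmetry group of the tiling by equilateral triangles. A $G$-surface of area $N$ is then the same as a gluing of $2N$ triangles in which $x_i$ has degree $6k_i$ and all other vertices have degree $6$. For $r=4$ it is a gluing of $N$ squares, with degrees $4k_i$ and $4$. Loops and multiple edges are allowed.

For a reflection $\sigma\in W$, the group $(1+\sigma)\Lambda$ is infinite cyclic. Let $R$ be the set of the $2r$ generators of these groups.
\begin{itemize}
\item For $r=6$ they are the vectors of $\Lambda$ of the two smallest nonzero lengths.
\item For $r=4$ they are $(\pm2,0)$, $(0,\pm2)$ and $(\pm1,\pm1)$.
\item For $r=3$ they form a regular hexagon, and for $r=2$ two perpendicular pairs.
\end{itemize}
So for $r=1,2,3,4,6$ the set $R$ is a root system of type $A_1$, $A_1\times A_1$, $A_2$, $B_2$, $G_2$ respectively. Put
\[
\Omega=\{m\alpha:\ \alpha\in R,\ m\ge1\},\qquad m(m\alpha)=m .
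\]

\subsection{Long bands}
The germs of charts of $S$, taken modulo $\Lambda$, form a principal $W$-bundle. It extends over $\Sigma$ to an unbranched covering $\tilde S\to S$, and $\tilde S$ is a possibly disconnected translation surface. Let $L^2$ be its area, and mark the points over $\Sigma$.

A \emph{cylinder} of $\tilde S$ will mean a maximal open cylinder of closed geodesics that avoid the marked points. Its height $\eta$ and period $w$ satisfy $\eta|w|\le L^2$. Call it \emph{tall} if $\eta>L$, and \emph{long} if $\eta>10L$. Its \emph{core} is the closed geodesic at half height.

\begin{lemma}\label{lm:Tall}
Distinct tall cylinders are disjoint. A point at distance at least $2L$ from the marked points lies in a tall cylinder.
\end{lemma}

\begin{proof}
If two distinct cylinders meet, they are not parallel, and a closed geodesic of one crosses the other completely. This is impossible if the geodesic is shorter than $L$ and the height exceeds $L$.

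At a point as in the statement, the exponential map is a local translation on the open disc $D$ of radius $2L$. By comparing areas, it is not injective on the disc of radius $0.6L$. So there is a vector $v$ with $0<|v|<1.2L$ such that $\exp(y+v)=\exp(y)$ for one point $y$, and hence on all of $D\cap(D-v)$. The segments from $y-v/2$ to $y+v/2$, with $y\perp v$ and $|y|\le L$, then map to closed geodesics. They lie in a cylinder of height at least $2L$.
\end{proof}

The group $W$ acts freely on $\tilde S$ and permutes the long cylinders. An element that preserves one of them cannot reverse its core, since it would have a fixed point there. So it is either trivial or the reflection fixing $w$, and in the latter case it turns the core halfway round.

Thus the images of the long cylinders are disjoint cylinders and M\"obius bands in $S$. We call them the \emph{long bands}. The holonomy along the core of a M\"obius band is a glide reflection $x\mapsto\sigma x+\xi$ in $G$. Hence its period $w=\xi+\sigma\xi$ lies in $\Omega$, and we call $m(w)$ its \emph{multiplicity}.

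Recall the Delaunay decomposition of $\tilde S$ \cite{MS}. Its vertices are the marked points. Its cells are convex polygons, each inscribed in an immersed disc with no marked point in its interior. It is canonical, so it descends to $S$. An edge is \emph{crossing} if it meets the core of a long cylinder.

\begin{lemma}\label{lm:Delaunay}
An edge that is not crossing has length at most $11L$. A crossing edge meets just one core, just once. Its vector is within $|w|$ of a vector of length $\eta$ perpendicular to $w$, where $\eta$ and $w$ belong to that cylinder. A cell has either no crossing sides, or two, joined by an arc of the core.
\end{lemma}

\begin{proof}
Consider a cell, inscribed in a disc with centre $o$ and radius $\varrho$. Suppose first that $o$ lies in no tall cylinder. Then $\varrho<2L$ by Lemma \ref{lm:Tall}, so the cell has diameter less than $4L$. It misses the cores of the long cylinders, which are at distance more than $5L$ from the marked points.

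Now suppose that $o$ lies in a tall cylinder, and develop this cylinder onto a strip. Let $o'$ be the foot of the perpendicular from $o$ to either boundary line. That line has a marked point within $|w|/2$ of $o'$, so $\varrho^2\le|o-o'|^2+|w|^2/4$. It follows that every point of the closed disc on or beyond the line is within $|w|/2$ of $o'$. In particular, every vertex is within $|w|/2$ of one of the two feet.

The part of the cell outside the strip is within $|w|<L$ of a marked point. The part inside misses all other tall cylinders. If our cylinder is not long, the cell therefore has no crossing side, and its diameter is at most $\eta+|w|\le11L$. If the cylinder is long, a side either has length at most $|w|$ or joins the neighbourhoods of the two feet. The remaining claims follow from convexity.
\end{proof}

\subsection{An upper bound}
Let $S^\circ$ be the complement in $S$ of the cores of the long M\"obius bands. It is connected, because these curves are one-sided. Call $S$ \emph{principal} if the covering $\tilde S\to S$ is trivial over $S^\circ$.

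\begin{lemma}\label{lm:Bound}
Consider the $G$-surfaces of type $\bk$ and area at most $N$ whose long M\"obius bands have multiplicities $m_1,\dots,m_\ell$. The number of principal ones is $O(N^{d}/m_1\cdots m_\ell)$, and the number of the others is $O(N^{d-1/2}/m_1\cdots m_\ell)$. The implied constants and an upper bound for $\ell$ depend only on $G$ and $\bk$.
\end{lemma}

\begin{proof}
Choose a chart on each Delaunay cell of $S$. Record the cell complex, the linear parts of the gluing maps, and which edges cross which long band. The number of edges is bounded in terms of $\bk$, and every core crosses an edge. So there are finitely many records, and we may fix one. Suppose it has $q$ long bands that are cylinders.

The record determines a local system $\mathcal V$ with fibre $\bR^2$. The vectors of the edges form a lattice point $z$ in the space $H^1(S,\Sigma;\mathcal V)$ of cellular cocycles, and $z$ determines $S$. The periods of the M\"obius bands are determined up to sign by the $m_i$, and we fix them too. Then $z$ lies in a translate of the subspace $Y$ on which these periods vanish.

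Let $\hat S$ be obtained from $S$ by replacing a small neighbourhood of each one-sided core by a disc. The local system extends to $\hat S$, and $\chi(\hat S)=n-|\bk|+\ell$. Counting Euler characteristics gives
\[
\dim H^1(\hat S,\Sigma;\mathcal V)=2(|\bk|-\ell)+\delta,\qquad\delta=\dim H^2(\hat S;\mathcal V).
\]
The orientation system is $\det\mathcal V$, and $\mathcal V\otimes\det\mathcal V\cong\mathcal V$. By Poincar\'e duality, $\delta$ is the dimension of the space of parallel sections of $\mathcal V$ over $S^\circ$. Hence $\delta=2$ if $S$ is principal, and $\delta\le1$ otherwise.

A M\"obius band $M$ has $\dim H^1(M,\partial M;\mathcal V)=1$. So restriction from $S$ to $S^\circ$ has a kernel of dimension at most $\ell$. The restriction of an element of $Y$ extends to $\hat S$. Thus
\[
\dim Y\le2|\bk|-\ell+\delta .
\]

Let $Y_0$ be the space of cocycles supported on the crossing edges. By Lemma \ref{lm:Delaunay}, such a cocycle is determined by its value on one crossing edge of each band. This value is arbitrary for a cylinder, and is any vector perpendicular to the core for a M\"obius band. Hence $\dim Y_0=2q+\ell$. These cocycles have period zero along the curves parallel to the cores, so $Y_0\subset Y$.

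The restriction of $z$ to the edges that are not crossing therefore lies in an affine space of dimension at most $2(|\bk|-\ell-q)+\delta$. Its entries are $O(\sqrt N)$, so it takes
\[
O(N^{|\bk|-\ell-q+\delta/2})
\]
values. Fix one of them. This determines the periods of all long bands, and it remains to choose the vector $v$ of one crossing edge in each band.

For a M\"obius band, $v$ lies on a given line and has length $O(N/m_i)$. This leaves $O(N/m_i)$ choices. For a cylinder, write its period $w$ as $g$ times a primitive vector. Then $v$ lies in a rectangle with one side parallel to $w$ of length $2|w|$, and the other of length $O(N/|w|)$. The rectangle meets $O(N/g)$ lattice lines parallel to $w$, each in $O(g)$ lattice points. This leaves $O(N)$ choices. The total is $O(N^{|\bk|+\delta/2}/m_1\cdots m_\ell)$.
\end{proof}

\subsection{Closing the ends}
Let $w\in\Omega^\ell$, and let $X$ be a surface with ends $w$. Cut the $i$-th maximal open cylinder along a closed geodesic and discard the infinite part. Then glue the geodesic to itself by a half turn. The atlas extends over the seam exactly when $G$ contains the glide reflection with this axis and with vector $w_i/2$. In that case we call the resulting M\"obius band a \emph{cap}.

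Let $M_w(N)$ be the weighted number of surfaces with ends $w$, with a cap chosen on every end, such that the total area is at most $N$ and all caps are long.

\begin{lemma}\label{lm:Caps}
We have
\[
\lim_{N\to\infty}\frac{M_w(N)}{N^d}=\frac{V(w)}{d!\,m(w_1)\cdots m(w_\ell)} .
\]
\end{lemma}

\begin{proof}
Write $w_i=m\alpha$, where $\alpha$ generates $(1+\sigma)\Lambda$. Let $\alpha=\xi_0+\sigma\xi_0$, and let $\xi_1$ generate the kernel of $1+\sigma$ on $\Lambda$. Then $\xi_0,\xi_1$ is a basis of $\Lambda$, so $|\alpha||\xi_1|=2$.

The glide reflections in $G$ with vector $w_i/2$ are $x\mapsto\sigma x+m\xi_0+j\xi_1$ for $j\in\bZ$. Their axes are $|\xi_1|/2$ apart. So the areas of the possible caps form an arithmetic progression with difference $|w_i||\xi_1|/2=m$ and first term in $(0,m]$. The sum of $e^{-h\cdot\text{area}}$ over these caps is $(1+O(h))/mh$, uniformly in $X$.

Drop for a moment the condition that the caps be long. The stated limit then follows from Theorem \ref{thm:Ends} and Karamata's Tauberian theorem.

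The weighted number of $X$ with $A(X)\le N$ is at most $eZ_w(1/N)=O(N^{d-\ell})$. Each end has $O(N)$ caps of area at most $N$. A cap that is not long has height $O(\sqrt N)$, which leaves only $O(\sqrt N)$ choices. So restoring the condition changes the count by $O(N^{d-1/2})$.
\end{proof}

\section{Proof of the Asymptotic Formula}\label{sec:Main}

\subsection{A constant term identity}
For $w\in\Lambda$, let $e^w$ be the corresponding character of the compact torus dual to $\Lambda$. Integrals are taken with the Haar probability measure. The following identity was conjectured by Macdonald \cite{Ma} and proved for all root systems by Opdam \cite{Op}:
\[
\int\Big(\prod_{\alpha\in R}(1-e^\alpha)\Big)^{x}=\prod_i\frac{\Gamma(1+d_ix)}{\Gamma(1+x)\,\Gamma(1+(d_i-1)x)}\qquad(x\ge0).
\]
It is often stated for integers $x$, and extends to real $x$ by Carlson's theorem. The $d_i$ are the degrees of the Weyl group. Here they are $2$ and $r$; for $r=1$ the second factor equals $1$. Put
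\[
D_r(s)=\frac{\Gamma(1-2s)}{\Gamma(1-s)^2}\cdot\frac{\Gamma(1-rs)}{\Gamma(1-s)\,\Gamma(1-(r-1)s)} .
\]
Since $\Phi_0(s)=\Gamma(1+s)\Gamma(1-s)$, the function (\ref{eqn:Phi}) is $\Phi_r=\Phi_0D_r$.

\begin{lemma}\label{lm:Macdonald}
The sums
\[
\mu_j=\frac1{j!}\sum_{\substack{w\in\Omega^j\\ w_1+\dots+w_j=0}}\frac1{m(w_1)\cdots m(w_j)}
\]
converge, and $\sum_{j\ge0}\mu_js^j=D_r(s)$.
\end{lemma}

\begin{proof}
For $0<t<1$ let
\[
U_t=\sum_{w\in\Omega}\frac{t^{m(w)}}{m(w)}e^w=-\log\prod_{\alpha\in R}(1-te^\alpha).
\]
As $t\to1$, this converges in every $L^j$ to $U=-\log\prod_\alpha(1-e^\alpha)$. Integrate $U_t^j$ termwise and use monotone convergence to get $j!\,\mu_j=\int U^j$. Macdonald's identity says that $\int e^{sU}=D_r(s)$ for $s\le0$. Since $U$ is bounded below, we may differentiate under the integral sign at $s=0$ from the left.
\end{proof}

\subsection{The asymptotic formula}
Let $M_\ell(N)$ be the number of $G$-surfaces of type $\bk$ and area at most $N$ with exactly $\ell$ long M\"obius bands. Each is counted with weight $1/|\Aut S|$, where automorphisms fix every marked point. Recall that $d=|\bk|+1$, and that $C$ is the finite sum (\ref{eqn:C}).

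\begin{theorem}\label{thm:Main}
For every $G$ and every $\bk$,
\begin{equation}\label{eqn:Main}
\sum_{\ell\ge0}\tau^\ell\lim_{N\to\infty}\frac{M_\ell(N)}{N^d}=\frac{C\big(\bk;\Phi_0(s)D_r(\tau s)\big)}{2r\cdot d!}.
\end{equation}
The weighted numbers of orientable and of non-orientable $G$-surfaces of type $\bk$ and area at most $N$ are, respectively,
\[
\frac{C(\bk;\Phi_0)}{2r\cdot d!}\,N^d+o(N^d)\qquad\text{and}\qquad
\frac{C(\bk;\Phi_r)-C(\bk;\Phi_0)}{2r\cdot d!}\,N^d+o(N^d).
\]
The second constant is positive. It is a polynomial over $\bQ$ in $\zeta(2),\zeta(3),\dots$, homogeneous of degree $2-\chi(S)$ when $\zeta(j)$ is given degree $j$.
\end{theorem}

\begin{proof}
The multiplicities of long bands are $O(\sqrt N)$. Summing Lemma \ref{lm:Bound} over them, the surfaces that are not principal contribute $O(N^{d-1/2}\log^\ell N)$ to $M_\ell(N)$.

Let $S$ be principal. Number its long M\"obius bands and choose a section of $\tilde S$ over $S^\circ$. There are $2r\cdot\ell!$ choices. Each gives a map $S^\circ\to T$, and presents $S$ as a surface with ends closed by long caps. Conversely, a surface closed by long caps is principal. Indeed, any other long band is disjoint from the caps, so it lies in an orientable surface and is a cylinder. Hence
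\[
M_\ell(N)=\frac1{2r\cdot\ell!}\sum_{\substack{w\in\Omega^\ell\\ \sum w_i=0}}M_w(N)+o(N^d).
\]
By Lemma \ref{lm:Bound}, $M_w(N)/N^d=O(1/\prod m(w_i))$ uniformly in $w$ and $N$. This bound is summable by Lemma \ref{lm:Macdonald}. Dominated convergence, Lemma \ref{lm:Caps} and Theorem \ref{thm:Ends} give
\begin{equation}\label{eqn:Sum}
2r\cdot d!\,\lim_{N\to\infty}\frac{M_\ell(N)}{N^d}=\frac1{\ell!}\sum_{w\in\Omega^\ell}\frac{[\epsilon_1\cdots\epsilon_\ell]\,C(\bk;B_w)}{m(w_1)\cdots m(w_\ell)} .
\end{equation}

Write $B=\Phi_0\cdot(1+\sum_{j\ge1}y_js^j)$, and regard $C(\bk;B)$ as a polynomial in the $y_j$. For $B=B_w$, the variable $y_j$ is the sum of the $\epsilon_I$ with $|I|=j$ and $w_I=0$. So the coefficient of $\epsilon_1\cdots\epsilon_\ell$ in a monomial $y_{j_1}\cdots y_{j_q}$ counts the ordered partitions of $\{1,\dots,\ell\}$ into blocks of sizes $j_1,\dots,j_q$, on each of which $w$ sums to zero.

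The monomial contributes to (\ref{eqn:Sum}) only if $j_1+\dots+j_q=\ell$. Its contribution is then
\[
\frac1{\ell!}\cdot\frac{\ell!}{j_1!\cdots j_q!}\prod_{i=1}^q j_i!\,\mu_{j_i}=\mu_{j_1}\cdots\mu_{j_q}.
\]
Thus multiplying (\ref{eqn:Sum}) by $\tau^\ell$ and summing over $\ell$ substitutes $\tau^j\mu_j$ for $y_j$. By Lemma \ref{lm:Macdonald} this proves (\ref{eqn:Main}).

A principal surface is orientable exactly when $\ell=0$. So the two counts follow from $\tau=0$ and $\tau=1$. The assertion on zeta values follows from the homogeneity of $C$, from $\log\Phi_0=\sum_{j\ge1}\zeta(2j)s^{2j}/j$, and from
\begin{equation}\label{eqn:Log}
\log\Phi_r(s)=\sum_{j\ge2}\big(r^j-(r-1)^j+2^j-2+(-1)^j\big)\frac{\zeta(j)}j\,s^j .
\end{equation}

All terms of (\ref{eqn:Sum}) are nonnegative. For positivity it is therefore enough to find one $w$ with $\ell\ge1$ and $V(w)>0$. Take $\alpha\in R$ and
\[
\ell=|\bk|-n+2,\qquad w=((\ell-1)\alpha,-\alpha,\dots,-\alpha).
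\]
Start from a half-infinite cylinder of period $(\ell-1)\alpha$. At $x_1$, split it into $k_1-1$ ends of period $-\alpha$ and one further cylinder. Split that cylinder at $x_2$ in the same way, and so on. The cylinder left after $x_n$ is the last end. The $n-1$ finite cylinders have bounded circumferences and arbitrary lattice heights. So $Z_w(h)$ is at least a positive multiple of $h^{-(n-1)}=h^{-(d-\ell)}$ for small $h$.
\end{proof}

\section{Examples}\label{sec:Examples}

When $b_0=1$ and $b_1=0$, the Feynman rule gives
\begin{align*}
C(2;B)&=b_3, & C(3;B)&=2b_4-\tfrac12b_2^2,\\
C(2,2;B)&=6b_4-b_2^2, & C(4;B)&=6b_5-2b_2b_3 .
\end{align*}

\subsection{The orientable case}
For $\Phi_0$ we have $b_2=\pi^2/6$ and $b_4=7\pi^4/360$. So $C(3;\Phi_0)=\pi^4/40$ and $C(2,2;\Phi_0)=4\pi^4/45$. Multiplication by the usual factor $2d/d!$ gives the known volumes $\pi^4/120$ and $\pi^4/135$ of the two strata of abelian differentials in genus two.

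\subsection{The case of one mirror}
For $r=1$ and $\bk=(2)$, the count is asymptotic to $\zeta(3)N^3/6$. This agrees with the series $\sum_m\binom m2q^m/(1-q^m)$ for one simple branch point in \cite{Le}, which is asymptotic to $\zeta(3)h^{-3}$ at $q=e^{-h}$.

\subsection{The case of squares}
For $r=4$, formula (\ref{eqn:Log}) gives
\begin{align*}
C(2;\Phi_4)&=14\zeta(3), & C(3;\Phi_4)&=\tfrac{101}{72}\pi^4,\\
C(2,2;\Phi_4)&=\tfrac{41}{9}\pi^4, & C(4;\Phi_4)&=972\zeta(5)+280\zeta(2)\zeta(3).
\end{align*}
The first value is $\mu_3$, and can be checked by hand. The parallel triples give $8\zeta(3)$, by Euler's identity $\sum_{a,b\ge1}1/(ab(a+b))=2\zeta(3)$. The multiples of the four rotations of $\{(1,1),(1,-1),(-2,0)\}$ give $4\zeta(3)$. Those of $\{(2,0),(0,2),(-2,-2)\}$ give $2\zeta(3)$.

So there are asymptotically $\frac7{24}\zeta(3)N^3$ quadrangulations with at most $N$ squares whose only irregular vertex has degree $8$.

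\subsection{The case of triangles}
For $r=6$ we obtain
\begin{align*}
C(2;\Phi_6)&=32\zeta(3), & C(3;\Phi_6)&=\tfrac{539}{120}\pi^4,\\
C(2,2;\Phi_6)&=\tfrac{637}{45}\pi^4, & C(4;\Phi_6)&=5616\zeta(5)+896\zeta(2)\zeta(3).
\end{align*}
The first line gives the two numbers quoted in the introduction. With two vertices of degree $12$, the proportion of orientable triangulations tends to $4/637$.

\subsection{The case of one vertex of large degree}
Let $r\ge3$. The pole of $\Phi_r$ nearest to the origin is the simple pole at $s=1/r$. Hence
\[
b_{k+1}\sim\frac{\Gamma(1-2/r)}{\Gamma(1-1/r)^2}\,r^k .
\]
Expand the exponential in $C(k;\Phi_r)=-k^{-2}[t^{k+1}]E(t)^{-k}$. The linear term is $(k-1)!\,b_{k+1}$. Repeated use of $\sum_{a=1}^{m-1}a!\,(m-a)!=O((m-1)!)$ bounds the term of order $q\ge2$ by
\[
K^q\,r^k\,k^{q-1}(k-2q+2)!/q!
\]
for a constant $K$. Since $k!/(k-j)!\ge(k/e)^j$, these terms add up to $O(r^k(k-2)!)$. The same estimate for $\Phi_0$ gives $C(k;\Phi_0)\sim2\,(k-1)!$ for odd $k$. So, as $k\to\infty$ through odd values, the limiting proportion of orientable surfaces is asymptotic to
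\[
\frac{2\,\Gamma(1-1/r)^2}{\Gamma(1-2/r)}\;r^{-k}.
\]

\begin{thebibliography}{CMSZ}

\bibitem[BO]{BO} S. Bloch, A. Okounkov, \emph{The character of the infinite wedge representation}, Adv. Math. 149 (2000), 1--60.

\bibitem[Bo]{Bo} A. Borodin, \emph{Periodic Schur process and cylindric partitions}, Duke Math. J. 140 (2007), 391--468.

\bibitem[CMSZ]{CMSZ} D. Chen, M. M\"oller, A. Sauvaget, D. Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020), 283--373.

\bibitem[CMZ]{CMZ} D. Chen, M. M\"oller, D. Zagier, \emph{Quasimodularity and large genus limits of Siegel--Veech constants}, J. Amer. Math. Soc. 31 (2018), 1059--1163.

\bibitem[CP]{CP} D. Chen, M. Prado, \emph{Counting differentials with fixed residues}, arXiv:2307.04221.

\bibitem[En]{En} P. Engel, \emph{Hurwitz theory of elliptic orbifolds, I}, Geom. Topol. 25 (2021), 229--274.

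\bibitem[EO1]{EO1} A. Eskin, A. Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001), 59--103.

\bibitem[EO2]{EO2} A. Eskin, A. Okounkov, \emph{Pillowcases and quasimodular forms}, in Algebraic Geometry and Number Theory, Progr. Math. 253, Birkh\"auser, 2006, 1--25.

\bibitem[FS]{FS} V. F\'eray, P. \'Sniady, \emph{Asymptotics of characters of symmetric groups related to Stanley character formula}, Ann. of Math. 173 (2011), 887--906.

\bibitem[GT]{GT} Q. Gendron, G. Tahar, \emph{Isoresidual fibration and resonance arrangements}, Lett. Math. Phys. 112 (2022).

\bibitem[Ge]{Ge} M. Gendulphe, \emph{What's wrong with the growth of simple closed geodesics on nonorientable hyperbolic surfaces}, arXiv:1706.08798.

\bibitem[GJ]{GJ} I. P. Goulden, D. M. Jackson, \emph{Maps in locally orientable surfaces, the double coset algebra, and zonal polynomials}, Canad. J. Math. 48 (1996), 569--584.

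\bibitem[HM]{HM} M. A. Hahn, H. Markwig, \emph{Tropical twisted Hurwitz numbers for elliptic curves}, arXiv:2403.00333.

\bibitem[IO]{IO} V. Ivanov, G. Olshanski, \emph{Kerov's central limit theorem for the Plancherel measure on Young diagrams}, in Symmetric Functions 2001, Kluwer, 2002, 93--151.

\bibitem[Le]{Le} T. Lemoine, \emph{Elliptic $b$-Hurwitz theory and Jack heat trace}, arXiv:2609.12256.

\bibitem[LS]{LS} V. P. Leonov, A. N. Shiryaev, \emph{On a method of calculation of semi-invariants}, Theory Probab. Appl. 4 (1959), 319--329.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Some conjectures for root systems}, SIAM J. Math. Anal. 13 (1982), 988--1007.

\bibitem[MS]{MS} H. Masur, J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991), 455--543.

\bibitem[No]{No} P. Norbury, \emph{Lengths of geodesics on non-orientable hyperbolic surfaces}, Geom. Dedicata 134 (2008), 153--176.

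\bibitem[Op]{Op} E. M. Opdam, \emph{Some applications of hypergeometric shift operators}, Invent. Math. 98 (1989), 1--18.

\bibitem[Sa]{Sa} A. Sauvaget, \emph{Virtual volumes of strata of meromorphic differentials with simple poles}, arXiv:2512.20819.

\bibitem[Sn]{Sn} P. \'Sniady, \emph{Gaussian fluctuations of characters of symmetric groups and of Young diagrams}, Probab. Theory Related Fields 136 (2006), 263--297.

\bibitem[Th]{Th} W. P. Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998), 511--549.

\end{thebibliography}

\end{document}
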